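\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ex}[thm]{Example}

\newcommand{\A}{\mathbb A}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\SL}{\mathrm{SL}_2}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sym}{\operatorname{Sym}}

\title{On stably polynomial rings with singular fibres\\ in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By a theorem of Asanuma, a finitely generated flat $k[x]$-algebra is stably polynomial if all its fibres are polynomial rings. We prove that, for a regular affine domain over an algebraically closed field $k$, the conclusion survives when the closed fibres are pinched along a hyperplane in an arbitrary manner. The dimension, the characteristic and the number of singular fibres are unrestricted.

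We apply this to decide when a threefold $a(x)y=F(x,z,t)$ is stably an affine space. The answer is complete in characteristic zero. In positive characteristic it covers all threefolds whose special curves have at most one singular point each. We also construct hyperplanes whose translates have any prescribed finite list of unibranch plane curve singularities.
\end{abstract}

\section{Introduction}

We fix an algebraically closed field $k$ of any characteristic. Rings are commutative, and $R^{[n]}$ stands for a polynomial ring in $n$ variables over $R$. Two $R$-algebras $B,B'$ are \emph{stably isomorphic} if $B^{[l]}\cong B'^{[m]}$ over $R$ for some $l,m$. An algebra over a field is \emph{stably polynomial} if it is stably isomorphic to that field.

The Zariski Cancellation Problem asks whether a stably polynomial ring must be a polynomial ring. Gupta found three-dimensional counterexamples in positive characteristic \cite{Gu}. In characteristic zero, counterexamples of dimension at least four have appeared recently (\cite{OAI}, \cite{ADWW}). Stably polynomial rings thus form a class of their own, and one is led to the following question.

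\medskip\noindent
{\bf Question 1.} How can one recognise a stably polynomial ring?

\medskip
The examples just mentioned are all stably polynomial for the same reason (\cite[Corollary 3.5]{As1}).

\medskip\noindent
{\bf Theorem I.} A finitely generated flat $k[x]$-algebra, all of whose fibres are polynomial rings, is stably isomorphic to $k[x]$ over $k[x]$.

\medskip
A natural test case for Question 1 is the family of domains
\begin{equation}\label{A}
A=\frac{k[X,Y,Z,T]}{(G)},\qquad G=a(X)Y-F(X,Z,T),\qquad \deg a\geqslant 1.
\end{equation}
Let $x$ be the image of $X$ in $A$. For a root $\lambda$ of $a$, put $C_\lambda=k[Z,T]/(F(\lambda,Z,T))$, so that $A/(x-\lambda)=C_\lambda^{[1]}$. Ghosh, Gupta and Pal \cite{GGP} characterise the condition $A=k^{[3]}$ when the characteristic is zero or $a$ has no simple root. They also find $K$-theoretic necessary conditions for $A$ to be stably polynomial.

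\medskip\noindent
{\bf Question 2.} Are these conditions sufficient? In particular, can $A$ be stably polynomial when some $C_\lambda$ is singular?

\medskip
Theorem I does not help here, since a singular fibre excludes any stable trivialisation over $k[x]$. The best known instance is the Russell cubic $x^2y+x+z^2+t^3=0$, whose stable triviality is recorded as an open problem in \cite[Section 1.1]{ADWW}. It is $\A^1$-contractible by Dubouloz and Fasel \cite{DF}, and its cylinder is flexible by Poloni \cite{Po}. Contractibility results for further members of the family are in \cite{DPO} and \cite{Gh}.

We extend Theorem I to singular fibres by giving up the isomorphism over $k[x]$. Call a $k$-algebra $E$ a \emph{pinched polynomial ring} if it can be embedded in some $\widetilde E=k[S,W_1,\dots,W_{n-1}]$ so that
\[
S^N\widetilde E\subseteq E\ \text{ for some }N\geqslant1,\qquad\text{and}\qquad E+S\widetilde E=\widetilde E .
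\]
Polynomial rings are of this kind, and so is $C^{[n-1]}$ for every $k$-subalgebra $C$ of $k[S]$ containing some $S^Nk[S]$. In general the singularity may vary along $S=0$. Our main result (Theorem \ref{main}) is the following.

\medskip\noindent
{\bf Theorem A.} Let $B$ be a regular affine $k$-domain and $x\in B\setminus k$. Suppose that $B\otimes_{k[x]}k(x)=k(x)^{[n]}$ and that $B/(x-\lambda)$ is a pinched polynomial ring for every $\lambda\in k$. Then $B$ is stably polynomial over $k$.

\medskip
For Question 2 this gives the next result (Theorem \ref{family}).

\medskip\noindent
{\bf Theorem B.} Let $A$ be as in \eqref{A}. If $k$ has positive characteristic, assume that each $C_\lambda$ has at most one singular point. The following are equivalent.
\begin{enumerate}
\item[(i)] $A^{[l]}=k^{[l+3]}$ for some $l\geqslant0$.
\item[(ii)] $A$ is regular and $K_j(k)\to K_j(A)$ is an isomorphism for all $j\geqslant 0$.
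\item[(iii)] $A$ is regular and every $\Spec C_\lambda$ is an integral curve whose normalisation is a bijective morphism from $\A^1$.
\end{enumerate}

\medskip
In particular, the Russell cubic is stably an affine space in every characteristic. Our proof uses neither a torus action nor a normal form for the singularities. It therefore applies to cusps that are not quasi-homogeneous, which occur in the family \eqref{A} in positive characteristic (Example \ref{wild}). It also yields hyperplanes whose translates have prescribed singularities (Corollary \ref{prescribed}).

Two questions remain open. We do not determine the least $l$ in Theorem B, so we do not decide whether $B^{[1]}=k^{[4]}$ forces $B=k^{[3]}$ in characteristic zero. For a curve $C_\lambda$ with several singular points in positive characteristic, we prove only (i)$\Rightarrow$(ii)$\Rightarrow$(iii).

Section \ref{pre} collects the known results that we need. Section \ref{fibres} compares $k[x]$-algebras through their fibres. In Section \ref{mainsec} we prove a recognition theorem, deduce Theorems A and B, and give applications and examples.

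\section{Preliminaries}\label{pre}

We write $\A^2_*=\A^2\setminus\{0\}$ and regard its points as column vectors. By the Quillen--Suslin Theorem (\cite{Q2}, \cite{Su1}), finitely generated projective modules over a stably polynomial ring are free.

We use the general form of Asanuma's theorem (\cite[Corollary 3.5]{As1}).

\begin{thm}\label{asanuma}
Let $R$ be a regular Noetherian ring and $B$ a finitely generated flat $R$-algebra whose fibres are polynomial rings in $n$ variables. Then, for some $m$, $B^{[m]}$ is the symmetric algebra of a finitely generated projective $R$-module.
\end{thm}

\noindent
{\bf Definition.} A \emph{stable fibration} is a flat affine morphism of finite type whose fibre rings, at all points of the base, are stably polynomial over the residue fields. For smooth varieties, we write $\cX\sim\cY$ if some smooth variety admits stable fibrations onto both $\cX$ and $\cY$. We use the same symbol for coordinate rings.

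\begin{lem}\label{fib}
The following hold for smooth varieties over any field.
\begin{enumerate}
\item[\rm(i)] If $\cE\to\cY$ is a stable fibration and $\cY$ is affine, then some $\cE\times\A^m$ is a vector bundle over $\cY$. Moreover, there is a stable fibration $\cY\times\A^N\to\cE$ over $\cY$, for some $N$.
\item[\rm(ii)] Stable fibrations are preserved by base change and composition. Hence $\sim$ is an equivalence relation.
\item[\rm(iii)] A stable fibration is an $\A^1$-weak equivalence, and so induces isomorphisms on $K$-groups.
\item[\rm(iv)] An affine morphism $\cE\to\cY$ is a stable fibration if all its fibre rings are stably polynomial of dimension $\dim\cE-\dim\cY$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) A trivialisation of the fibre over a point spreads to an open subset of the closure of that point. By Noetherian induction, one number of additional variables makes all fibres polynomial, and Theorem \ref{asanuma} applies. For the second assertion, map a trivial bundle onto the vector bundle $\cE\times\A^m$ and project to $\cE$.

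(ii) Base change is clear. A fibre of a composite is the total space of a stable fibration over a stably polynomial ring. It is stably polynomial by (i), because the vector bundle is trivial.

Assertion (iii) is Zariski local on the base and follows from (i). In (iv), an equidimensional morphism from a Cohen--Macaulay variety to a regular one is flat.
\end{proof}

If $f,g$ are elements of a regular affine domain $B$, not both zero, then
\begin{equation}\label{jou}
\Spec B[V,W]/(fV+gW-1)\longrightarrow \Spec B\setminus\{f=g=0\}
\end{equation}
is a locally trivial $\A^1$-bundle. In particular, its source is a smooth affine variety. The first column map $\SL\to\A^2_*$ is an instance.

We write $[-,-]$ and $[-,-]_\bullet$ for morphisms in the unpointed and the pointed $\A^1$-homotopy category. Algebraic $K$-theory of smooth varieties is representable there, and homotopy purity identifies $\cX/(\cX\setminus\cZ)$ with the Thom space of the normal bundle of a smooth closed subvariety $\cZ$ \cite{MV}. The next result is due to Asok, Hoyois and Wendt \cite[Section 4]{AHW}.

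\begin{thm}\label{ahw}
Let $\cY=\Spec B$ be smooth over $k$. Then $[\cY,B\SL]$ is the set of isomorphism classes of $\SL$-torsors on $\cY$. The group $[\cY,\SL]$ is the quotient of $\SL(B)$ by the subgroup of matrices $g(1)$, where $g(\tau)\in\SL(B[\tau])$ and $g(0)=1$.
\end{thm}

Morel \cite[Corollary 6.43]{Mo} identifies $[\SL,\SL]$ with the Grothendieck--Witt group of $k$, which is $\bZ$ since $k$ is algebraically closed. The tautological matrix generates $K_1(\SL)/k^*\cong\bZ$ \cite{Su2}. We record the consequence.

\begin{thm}\label{morel}
The natural map $[\SL,\SL]\to K_1(\SL)/k^*$ is an isomorphism of infinite cyclic groups, and the identity map of $\SL$ is a generator. Consequently $[\Sigma\SL,B\SL]_\bullet\to\widetilde K_0(\Sigma\SL)$ is bijective.
\end{thm}

\section{Some properties of generically polynomial algebras}\label{fibres}

In this section $R=k[x]$. The first two lemmas adapt constructions of Asanuma (\cite{As1}, \cite{As2}). We include proofs because our algebras need not be smooth over $R$.

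Let $0\neq b\in R$ and let $D$ be a finitely generated $R/(b)$-algebra. Choose a polynomial ring $P$ over $R$ and a surjection $P\to D$ with kernel $I$. Put
\[
M_b(D)=P[I/b]\subseteq P[1/b].
\]

\begin{lem}\label{pres}
Up to stable isomorphism over $R$, the ring $M_b(D)$ is independent of the surjection. It is also unchanged when $D=D_1\times D_2$ is replaced by $D_1^{[1]}\times D_2$, where $b=b_1b_2$ with $b_1,b_2$ coprime and $D_i=D/b_iD$.
\end{lem}

\begin{proof}
Any two systems of generators lie in a third. Adding a generator $W$ replaces $I$ by $(I,W-\psi)$ for some $\psi\in P$, and so adjoins the variable $(W-\psi)/b$ to $P[I/b]$. For the second assertion, $D_1^{[1]}\times D_2=P[W]/(I,b_1W)$. This presentation adjoins the variable $W/b_2$ to $P[I/b]$.
\end{proof}

We fix some notation. Let $B\supseteq R$ be a regular affine domain such that $B_a=R_a[t_1,\dots,t_n]=R_a^{[n]}$, where $0\neq a\in R$ and $t_i\in B$. Write
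\[
B=R[t_1,\dots,t_n,z_1,\dots,z_m]=P/J,\qquad P=R[T_1,\dots,T_n,Z_1,\dots,Z_m].
\]
There are $\phi_j\in R_a[T]$ with $z_j=\phi_j(t)$, and $J_a$ is generated by the elements $Z_j-\phi_j(T)$. For an indeterminate $u$, let
\[
H=P[u,J/u]
\]
be the extended Rees algebra. Since $P$ and $B$ are regular, $J/J^2$ is projective of rank $m$ over $B$, and
\begin{equation}\label{rees}
H_u=P[u^{\pm1}],\qquad H/uH=\Sym_B(J/J^2).
\end{equation}
Thus $H$ is a regular affine domain.

\begin{lem}\label{approx}
For all large $N$, the ring $M_{a^N}(B/a^NB)$ is regular and $M_{a^N}(B/a^NB)\sim B$.
\end{lem}

\begin{proof}
Put $M=P[J/a^N]$. By \eqref{rees}, $u$ is a prime element of $H$ which does not divide $a$. So $u$, and hence $u-a^N$, is a non-zero-divisor modulo $a$. As $H$ is a domain, $a$ is then a non-zero-divisor modulo $u-a^N$. Therefore $H/(u-a^N)$ embeds in its localisation $P_a$, with image $M$. In particular $M$ is Cohen--Macaulay and
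\begin{equation}\label{modA}
M/aM=\Sym_B(J/J^2)\otimes_B B/aB .
\end{equation}

Choose $e$ with $a^e(Z_j-\phi_j(T))\in J$ for all $j$, and let $N>e$. Then $Z_j-\phi_j(T)\in aM$. Hence $t_i\mapsto T_i$, $z_j\mapsto\phi_j(T)$ defines a homomorphism $B\to M$, which modulo $a$ is the structure map of \eqref{modA}. Also $M_a=B_a[Z_1,\dots,Z_m]$. So all fibres of $B\to M$ are polynomial rings in $m$ variables. The map is flat because $M$ is Cohen--Macaulay and $B$ is regular. It is thus a stable fibration.
\end{proof}

\begin{prop}\label{compare}
Let $B,B'\supseteq R$ be regular affine domains whose generic fibres are stably polynomial over $k(x)$. Suppose that, for each $\lambda\in k$, one of the following holds:
\begin{enumerate}
\item[\rm(a)] $B/(x-\lambda)$ and $B'/(x-\lambda)$ are regular and stably isomorphic;
\item[\rm(b)] $B$ and $B'$ become stably isomorphic over $R_{(x-\lambda)}$.
\end{enumerate}
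Then $B\sim B'$.
\end{prop}

\begin{proof}
After adjoining variables, we may choose a non-constant square-free $a\in R$ such that $B_a$ and $B'_a$ are polynomial rings over $R_a$. Let $\lambda$ be a root of $a$. For every $N$, the $R$-algebras $B/(x-\lambda)^N$ and $B'/(x-\lambda)^N$ are stably isomorphic. This is clear in case (b). In case (a) it holds because smooth algebras have only trivial infinitesimal deformations. By Lemma \ref{pres}, $M_{a^N}(B/a^NB)$ and $M_{a^N}(B'/a^NB')$ are stably isomorphic. Now apply Lemma \ref{approx}.
\end{proof}

The next result will allow us to treat the singular fibres one at a time. Note that $x$ is not assumed to be a coordinate in any $B^{[l]}$.

\begin{prop}\label{move}
Let $B\supseteq R$ be an affine domain which is stably polynomial over $k$. Suppose that $B_a=R_a^{[n]}$ for some $a\in R$ with $a(0)\ne0$. Then
\[
\Spec B[u,V,W]/(xV+uW-1)\sim\SL .
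\]
\end{prop}

\begin{proof}
We keep the notation $P,J,H$. Here $J/J^2$ is free, so $H/uH=B^{[m]}$. The ring
\[
H_a=R_a\big[T_1,\dots,T_n,\ u,\ (Z_1-\phi_1)/u,\dots,(Z_m-\phi_m)/u\big]
\]
is a polynomial ring over $R_a$ in the displayed elements. Let $\sigma$ be its $R_a$-automorphism which sends $u$ to $u+a^N$ and fixes the other variables. For $h\in H$ we have a finite expansion
\[
\sigma^{\pm1}(h)=h+\sum_{j\geqslant1}(\pm a^N)^jh_j,
\]
with $h_j\in H_a$ independent of $N$. Since $H$ is finitely generated, $\sigma$ restricts to an automorphism of $H$ for large $N$. Fix such an $N$ and put $c=a(0)^N\neq0$. Consider the regular affine domains
\begin{align*}
E_1&=B[u,V,W]/(xV+uW-1),\\
E_2&=H[V,W]/(xV+uW-1),\\
E_3&=H[V,W]/(xV+(u+c)W-1),\\
E_4&=k[x,u,V,W]/(xV+(u+c)W-1).
\end{align*}
Since $\sigma(u)\equiv u+c\pmod x$, the map $\sigma$ followed by a change of $V$ gives $E_2\cong E_3$. Also $\Spec E_4\cong\SL$.

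We apply Proposition \ref{compare} over $k[u]$. The fibres of $E_1$ and $E_2$ at $u=0$ are $B_x^{[1]}$ and $B_x^{[m+1]}$. All their other fibres, including the generic ones, are stably polynomial. Hence $E_1\sim E_2$. The fibres of $E_3$ and $E_4$ at $u=-c$ are polynomial rings over $k[x^{\pm1}]$. The fibre of $E_3$ at $u=0$ is $B^{[m+1]}$, and all remaining fibres of $E_3$ and $E_4$ are polynomial rings. Hence $E_3\sim E_4$.
\end{proof}

\section{Main Theorems}\label{mainsec}

Dubouloz and Fasel \cite{DF} prove that the Russell cubic is $\A^1$-contractible by comparing the complement of a line with $\A^2_*$ through affine bundles. The next theorem shows that information of this kind determines the stable isomorphism class.

\begin{thm}\label{rec}
Let $\cX=\Spec B$ be a smooth affine variety and $\cZ=\Spec B/I$ a closed subvariety of codimension two. Put $\cX^\circ=\cX\setminus\cZ$. Suppose that
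\begin{enumerate}
\item[\rm(a)] $B/I$ is stably polynomial;
\item[\rm(b)] $\cX^\circ\sim\SL$;
\item[\rm(c)] the class of $B/I$ in $K_0(B)$ is zero.
\end{enumerate}
Then $B$ is stably polynomial.
\end{thm}

\begin{proof}
By (b) and Lemma \ref{fib}, there is a stable fibration $\cJ=\SL\times\A^n\to\cX^\circ$. We shall construct a stable fibration $\cX\times\A^m\to\A^2$.

\smallskip\noindent
{\it Step 1: $I$ is generated by two elements.}
By (a), $\cZ$ is smooth with trivial normal bundle, so $\operatorname{Ext}^1_B(I,B)\cong B/I$. By Serre's construction \cite{Se}, a generator of this module gives an exact sequence
\[
0\to B\to L\to I\to0,
\]
with $L$ projective of rank two and of trivial determinant. The pull-back of $L$ to the affine variety $\cJ$ is an extension of trivial line bundles, and so is trivial. Hence the class of $L$ in $[\cX,B\SL]$ becomes trivial on $\cX^\circ$.

Let $Q=\cX/\cX^\circ$. By purity and (a), $Q\simeq\A^2/\A^2_*\simeq\Sigma\SL$. The cofibre sequence of $\cX^\circ\subset\cX$ gives a commutative diagram with exact rows of pointed sets:
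\[
\begin{array}{ccccccc}
[\cX^\circ,\SL]&\to&[Q,B\SL]_\bullet&\to&[\cX,B\SL]&\to&[\cX^\circ,B\SL]\\
\downarrow&&\downarrow&&\downarrow&&\downarrow\\
K_1(\cX^\circ)&\stackrel{\partial}{\to}&K_0(\cZ)&\to&K_0(\cX)&\to&K_0(\cX^\circ).
\end{array}
\]
Here $K_0(\cZ)=\bZ$. The map $\partial$ kills $k^*$ and is onto by (c). By Theorem \ref{morel}, the first vertical map is onto modulo $k^*$ and the second is bijective. So the first map in the top row is onto, and the second is trivial. By exactness the class of $L$ in $[\cX,B\SL]$ is trivial. Thus $L$ is free by Theorem \ref{ahw}, and $I=(r_1,r_2)$. We regard the column $r=(r_1,r_2)^t$ as a morphism $\cX\to\A^2$.

\smallskip\noindent
{\it Step 2: comparison of $r$ with the projection of $\cJ$.}
For a $k$-algebra $D$, let $\cP(D)$ be the set of matrices $\Phi(e)$, where $\Phi\in\SL(k[T_1,\dots,T_N])$ and $e\in D^N$, for some $N$. This is a subgroup of $\SL(D)$, functorial in $D$. We claim that there are a stable fibration $p:\cJ\to\A^2_*$ and a matrix $g\in\cP(k[\cJ])$ such that
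\begin{equation}\label{rgp}
r=g\,p\quad\text{on }\cJ .
\end{equation}

Let $\kappa\in K_1(\A^2_*)\cong K_1(\SL)$ correspond to the tautological matrix. By the localisation sequence for $\A^2_*\subset\A^2$, its boundary generates $K_0(\{0\})$. As $r$ is smooth along $r^{-1}(0)=\cZ$, we get $\partial(r^*\kappa)=\pm1$. So $r^*\kappa$ generates $K_1(\cX^\circ)/k^*\cong\bZ$.

On $\cJ$ the column $r$ is unimodular. Complete it to $\hat r\in\SL(k[\cJ])$, whose class in $K_1(\cJ)$ is the pull-back of $r^*\kappa$. Let $\pi:\cJ\to\SL$ be the projection. By Theorem \ref{morel}, $\hat r$ and $\pi^{\pm1}$ have the same class in $[\cJ,\SL]$. After composing $\pi$ with matrix inversion if necessary, $g=\hat r\pi^{-1}$ has trivial class. Let $p$ be the first column of $\pi$. Then \eqref{rgp} holds.

By Theorem \ref{ahw}, there is $\gamma(\tau)\in\SL(k[\cJ][\tau])$ with $\gamma(0)=1$ and $\gamma(1)=g$. Let $\Lambda$ be the coordinate ring of the affine space $\mathrm{M}_2\times\A^n$, where $\mathrm M_2$ is the space of $2\times2$ matrices, and let $\delta\in\Lambda$ be the determinant. The map
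\[
(\mu,w)\mapsto(\mu\cdot\operatorname{diag}(1,\delta^{-1}),w)
\]
retracts $\Spec\Lambda_\delta$ onto $\cJ=\{\delta=1\}$. Pulling back along it, we regard $\gamma$ as an element of $\SL(\Lambda_\delta[\tau])$. Since $\gamma(0)=1$, the matrix $\gamma(\delta^N)$ lies in $\SL(\Lambda)$ for large $N$. Its restriction to $\cJ$ is $g$. This proves the claim.

\smallskip\noindent
{\it Step 3: modifying $r$ away from a hypersurface.}
On $\cX\times\A^4$, with new coordinates $v_{ij}$ $(1\leqslant i,j\leqslant2)$, put
\[
h_i=r_i+v_{i1}r_1^2+v_{i2}r_2^2\qquad(i=1,2).
\]
Call a pair $(\cV,\rho)$ \emph{admissible} if $\cV=\cX\times\A^4\times\A^m$ for some $m$ and $\rho=\Gamma r$ with $\Gamma\in\cP(k[\cV])$. The entries of $\rho$ then generate $Ik[\cV]$. Let $\cV^\circ$ be the preimage of $\cX^\circ$. For a point $c$ of $\A^2$, not necessarily closed, let $\cV^\circ_c$ be the fibre of $h=(h_1,h_2):\cV^\circ\to\A^2$, and let
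\[
\rho_c:\cV^\circ_c\longrightarrow(\A^2_*)_{k(c)}
\]
be induced by $\rho$. Since $r_1^2$ and $r_2^2$ have no common zero on $\cX^\circ$, the projection $\cV^\circ_c\to\cX^\circ_{k(c)}$ is a locally trivial bundle of affine spaces, and $\dim\cV^\circ_c=\dim\cV-2$.

\smallskip\noindent
{\it Claim.} Let $(\cV,\rho)$ be admissible and $0\neq\xi\in Ik[\cV]$. There is an admissible pair $(\cV\times\A^{m'},\rho')$ such that $\rho'\equiv\rho\pmod\xi$, and such that $\rho'_c$ is a stable fibration whenever $\xi$ is invertible on $\cV_c^\circ$.

\smallskip
The affine open set $\cV_\xi=\{\xi\neq0\}$ maps to $\cX^\circ$. By Lemma \ref{fib}(i), there is a stable fibration
\[
\psi:\cV_\xi\times\A^{m_1}\longrightarrow\cV_\xi\times_{\cX^\circ}\cJ
\]
over $\cV_\xi$. Pull $p$ and $g$ back along $\psi$. By \eqref{rgp}, on $\cV_\xi\times\A^{m_1}$ we have
\[
\rho=\Gamma g\,p=\Phi(e/\xi^j)\,p
\]
for some $\Phi\in\SL(k[T_1,\dots,T_N])$, $e\in k[\cV\times\A^{m_1}]^N$ and $j\geqslant0$.

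We now use Quillen's dilation argument \cite{Q2}. Let $U$ and $W=(W_1,\dots,W_N)$ be new variables. The matrix $\Phi(T/U^j+W)\Phi(T/U^j)^{-1}$ has entries in $k[T,U^{\pm1},W]$ and equals $1$ at $W=0$. So, for large $q$,
\[
\Delta(T,U,W)=\Phi(T/U^j+U^qW)\,\Phi(T/U^j)^{-1}
\]
lies in $\SL(k[T,U,W])$ and is congruent to $1$ modulo $U$. On $\cV\times\A^{m_1}\times\A^N$ put $\rho'=\Delta(e,\xi,W)\rho$. This pair is admissible, $\rho'\equiv\rho\pmod\xi$, and
\[
\rho'=\Phi(e/\xi^j+\xi^qW)\,p\qquad\text{where }\xi\neq0 .
\]

Suppose that $\xi$ is invertible on $\cV^\circ_c$, and work over $k(c)$. The map $p$ is the composite
\[
\cV^\circ_c\times\A^{m_1}\longrightarrow\cV^\circ_c\times_{\cX^\circ}\cJ\longrightarrow\cJ\longrightarrow\A^2_*
\]
of three stable fibrations. The entries of $W'=e/\xi^j+\xi^qW$ are coordinates on the factor $\A^N$ over $\cV^\circ_c\times\A^{m_1}$. Hence $(p,W')$ is a stable fibration onto $\A^2_*\times\A^N$. We obtain $\rho'_c$ by following it with the automorphism $(y,w)\mapsto(\Phi(w)y,w)$ and the projection to $\A^2_*$. This proves the Claim.

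\smallskip\noindent
{\it Step 4: conclusion.}
Write $h=\Omega r$, where $\Omega=1+(v_{ij}r_j)$, and put $h_0=1-\det\Omega$. All of $h_0,h_1,h_2$ lie in $Ik[\cX\times\A^4]$. Starting from $(\cX\times\A^4,r)$, apply the Claim with $\xi=h_0$, then with $\xi=h_1$, then with $\xi=h_2$. Let $(\cV,\rho)$ be the result. We check that $\rho_c$ is a stable fibration for every $c=(c_1,c_2)$.
\begin{itemize}
\item If $c_2\neq0$, the third application ensures this.
\item If $c_2=0$ and $c_1\neq0$, the second application ensures this. The third only composes $\rho_c$ with a projection.
\item If $c=0$, then $\Omega r=0$ on $\cV_c^\circ$, where $r$ has no zero. So $\det\Omega=0$ and $h_0=1$ there. The first application ensures the assertion, and the other two only compose $\rho_c$ with projections.
\end{itemize}
By Lemma \ref{fib}(iv), $(\rho,h):\cV^\circ\to\A^2_*\times\A^2$ is a stable fibration. Hence so is $\rho:\cV^\circ\to\A^2_*$. The remaining fibre $\rho^{-1}(0)$ is the product of $\cZ$ with an affine space, and has codimension two in $\cV$. By (a) and Lemma \ref{fib}(iv), $\rho:\cV\to\A^2$ is a stable fibration. So is the composite $\cV\to\Spec k$. As $k[\cV]$ is a polynomial ring over $B$, the theorem follows.
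\end{proof}

We can now prove Theorem A.

\begin{thm}\label{main}
Let $B$ be a regular affine $k$-domain and $x\in B\setminus k$, with $B\otimes_{k[x]}k(x)=k(x)^{[n]}$. If $B/(x-\lambda)$ is a pinched polynomial ring for every $\lambda\in k$, then $B$ is stably polynomial.
\end{thm}

\begin{proof}
Only finitely many fibres $B/(x-\lambda)$ fail to be polynomial rings, and we use induction on their number. If there are none, Theorem I applies. Otherwise we may assume that $E=B/xB$ is one of them.

Choose $a\in k[x]$ with $a(0)\neq0$ and $B_{xa}=k[x]_{xa}[t_1,\dots,t_n]$. Glue $\Spec B_x$ and $\Spec k[x]_a[t_1,\dots,t_n]$ along $\Spec B_{xa}$. The result is affine over $\Spec k[x]$. It is therefore the spectrum of a regular affine domain $B'$ with
\[
B'_x=B_x,\qquad B'_a=k[x]_a^{[n]}.
\]
By induction, $B'$ is stably polynomial.

Let $E\subseteq\widetilde E$, $S$ and $N$ be as in the definition of a pinched polynomial ring. Put $\mathfrak p=E\cap S\widetilde E$, and let $I$ be its preimage in $B$. We verify the hypotheses of Theorem \ref{rec}.

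We have $B/I=\widetilde E/S\widetilde E=k^{[n-1]}$. So $I$ has height two and (a) holds. As an $E$-module, $\widetilde E$ is isomorphic to the ideal $S^N\widetilde E$ of $E$, and so is finitely generated. The exact sequence of $B$-modules
\[
0\to\widetilde E\stackrel{S}{\longrightarrow}\widetilde E\to B/I\to0
\]
gives (c).

Let $g\in B$ lift $S^N$. Since $\mathfrak p^{2N}\subseteq S^NE$, the radical of $(x,g)$ is $I$. Put
\[
D=B[V,W]/(xV+gW-1),\qquad D'=B'[u,V,W]/(xV+uW-1).
\]
By \eqref{jou}, $\Spec D\sim\cX^\circ$. By Proposition \ref{move}, $\Spec D'\sim\SL$. Now $D_x=B_x^{[1]}$ and $D'_x=B_x^{[2]}$, while
\[
D/xD=\widetilde E[S^{-1}]^{[1]},\qquad D'/xD'=k[u^{\pm1}]^{[n+1]}.
\]
The last two rings are regular and stably isomorphic. Proposition \ref{compare} gives $D\sim D'$, which proves (b).
\end{proof}

Next we prove Theorem B in a slightly more precise form.

\begin{thm}\label{family}
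For every domain $A$ as in \eqref{A}, the implications {\rm(i)}$\Rightarrow${\rm(ii)}$\Rightarrow${\rm(iii)} of Theorem B hold. The implication {\rm(iii)}$\Rightarrow${\rm(i)} holds if $k$ has characteristic zero, or if each $C_\lambda$ has at most one singular point.
\end{thm}

\begin{proof}
(i)$\Rightarrow$(ii): This is homotopy invariance of $K$-theory for regular rings.

\smallskip\noindent
(ii)$\Rightarrow$(iii): We begin with the argument of \cite[Theorem 4.1]{GGP}. The maps $k[x]\to A$ and $k[x]_a\to A_a=k[x]_a^{[2]}$ induce isomorphisms on all $G_j$. The localisation sequences, the Five Lemma, d\'evissage and homotopy invariance \cite{Q1} show that $G_j(k)\to G_j(C_\lambda)$ is an isomorphism for every root $\lambda$. In particular $C_\lambda\neq0$. As $A$ is regular with $K_0(A)=\bZ$, it is factorial. Hence $C_\lambda$ is a domain by \cite[Proposition 3.4]{GGP}.

Let $\nu:\widetilde{\mathcal C}\to\mathcal C=\Spec C_\lambda$ be the normalisation, and let $Z_0$ denote the group of zero-cycles. The exact sequence
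\[
G_1(\mathcal C)\to k(\mathcal C)^*\to Z_0(\mathcal C)\to G_0(\mathcal C)\to\bZ\to0
\]
shows that the composite
\[
k(\mathcal C)^*/k^*\stackrel{\operatorname{div}}{\longrightarrow}Z_0(\widetilde{\mathcal C})\stackrel{\nu_*}{\longrightarrow}Z_0(\mathcal C)
\]
is an isomorphism. So $\widetilde{\mathcal C}$ has only constant units, and $\operatorname{Pic}\widetilde{\mathcal C}\cong\ker\nu_*$ is a free abelian group. This group is also divisible, being a quotient of the group of points of the Jacobian of the smooth completion. It is therefore zero. Thus $\nu$ is bijective and $\widetilde{\mathcal C}$ is a factorial affine curve with constant units, that is, $\widetilde{\mathcal C}\cong\A^1$.

\smallskip\noindent
(iii)$\Rightarrow$(i): In characteristic zero, the Lin--Zaidenberg Theorem \cite{ZL} (with the Lefschetz principle) says that a plane curve as in (iii) is given in suitable coordinates by $Z^i=T^j$, with $i,j$ coprime. So in both cases $C_\lambda$ has at most one singular point. Choose the coordinate $S$ of its normalisation to vanish over that point. Then $C_\lambda$ contains some $S^Nk[S]$, so $A/(x-\lambda)=C_\lambda^{[1]}$ is a pinched polynomial ring. Theorem \ref{main} applies.
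\end{proof}

The next corollary relates this to the Cancellation Problem and to the Epimorphism Problem.

\begin{cor}\label{zcp}
Let $A$ satisfy the hypothesis and the equivalent conditions of Theorem B, and suppose that some $C_\lambda$ is singular. Then $A$ is stably polynomial but $A\neq k^{[3]}$. In characteristic zero, for all large $l$ the polynomial $G$ is a hyperplane in $k[X,Y,Z,T]^{[l]}$ which is not a coordinate.
\end{cor}

\begin{proof}
If $A=k^{[3]}$, then every $C_\lambda$ equals $k^{[1]}$ by \cite[Theorem 4.1(ii),(iii)]{GGP}. This proves the first assertion.

For large $l$ the quotient of $k[X,Y,Z,T]^{[l]}$ by $G$ is $A^{[l]}=k^{[l+3]}$. Suppose that $G$ is a coordinate, and put $f=F(\lambda,Z,T)$. Then $G+c$ defines a stably polynomial threefold for every $c\in k$. By Theorem \ref{family}, each curve $f=c$ has normalisation $\A^1$. In characteristic zero this curve is smooth for general $c$. So $f$ is a coordinate by the Abhyankar--Moh--Suzuki Theorem (\cite{AM}, \cite{Suz}), although $f=0$ is singular.
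\end{proof}

The fibres in Theorem A need not come from plane curves. This gives the following realisation result.

\begin{cor}\label{prescribed}
Let $\mathcal O_1,\dots,\mathcal O_s$ be the complete local rings of singular irreducible plane curve germs over $k$. Let $\lambda_1,\dots,\lambda_s\in k$ be distinct. There are $n$ and $x\in k^{[n]}$ with the following properties.
\begin{enumerate}
\item[\rm(i)] The map $x:\A^n\to\A^1$ is a trivial $\A^{n-1}$-bundle outside the $\lambda_i$.
\item[\rm(ii)] The fibre over $\lambda_i$ is a vector bundle over a curve with exactly one singular point, whose complete local ring is $\mathcal O_i$.
\end{enumerate}
\end{cor}

\begin{proof}
Identify the normalisation of $\mathcal O_i$ with $k[[S]]$ and put $C_i=k[S]\cap\mathcal O_i$. This affine domain contains some $S^Nk[S]$, and its completion at its only singular point $o_i$ is $\mathcal O_i$. Write $C_i=k[Z_0,\dots,Z_m]/\mathfrak a_i$, with $m$ independent of $i$. Since $C_i$ is a local complete intersection, $L_i=\mathfrak a_i/\mathfrak a_i^2$ is projective of rank $m$. The differential $L_i\otimes k(o_i)\to k^{m+1}$ has a one-dimensional kernel. Choose a linear map $\theta_i:L_i\to C_i$ which is non-zero on that kernel.

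Let $I_i\subset P=k[x,Z_0,\dots,Z_m]$ be generated by $(x-\lambda_i)^2$ and the elements $g+(x-\lambda_i)g'$, where $g\in\mathfrak a_i$ and $g'$ lifts $\theta_i(g)$. Put
\[
b=\prod_i(x-\lambda_i)^2,\qquad I=\bigcap_iI_i,\qquad B=P[I/b].
\]
Then $B_b=P_b$. Over a neighbourhood of a point of $\Spec P/I_i$, the ring $B$ is defined by equations
\[
bY_j=g_j+(x-\lambda_i)g'_j\qquad(1\leqslant j\leqslant m),
\]
where the $g_j$ are local generators of $\mathfrak a_i$. By the choice of $\theta_i$, their Jacobian matrix has rank $m$ along $x=\lambda_i$. So $B$ is regular.

Two such systems $(Y_j)$ differ by an affine linear transformation. Hence the fibre over $\lambda_i$ is a torsor under a vector bundle on the affine curve $\Spec C_i$, and so is a vector bundle. It becomes trivial over $k[S]$, so its coordinate ring is a pinched polynomial ring. By Theorem \ref{main}, $B^{[l]}=k^{[n]}$ for some $l$ and $n$, and $x\in B^{[l]}$ is as required.
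\end{proof}

We end with three examples.

\begin{ex}{\rm
Let $b\in k[X]$ be non-constant and square-free, let $d\geqslant2$, and let $i,j\geqslant2$ be coprime. In every characteristic, the ring
\[
k[X,Y,Z,T]/(b(X)^dY+b(X)+Z^i+T^j)
\]
satisfies condition (iii) of Theorem B. It is stably polynomial and is not $k^{[3]}$. The case $b=X$ gives the Koras--Russell threefolds of the first kind.}
\end{ex}

\begin{ex}\label{wild}{\rm
Let $k$ have characteristic two and $f=T^4+Z^6+Z^7$. The curve $f=0$ is singular only at the origin, and its normalisation is $Z=S^4$, $T=S^6+S^7$. We have $T^2+Z^3+Z^2T=S^{15}$, and the two least positive orders of functions at the cusp are $4$ and $6$. So its value semigroup needs at least three generators, and the cusp is not of the form $Z^i=T^j$, even formally. Nevertheless $k[X,Y,Z,T]/(X^2Y+X+f)$ is stably polynomial and is not $k^{[3]}$.}
\end{ex}

\begin{ex}{\rm
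Regularity cannot be read off from the fibres. The ring $k[X,Y,Z,T]/(X^2Y+Z^2+T^3)$ has the same fibres over $k[x]$ as the Russell cubic. It is singular, and hence not stably polynomial.}
\end{ex}

\end{document}
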